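\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\H{\mathcal H}
\def\eps{\epsilon}
\begin{document}
\title{Sharp $k$-plane maximal estimates and $(n,k,t)$-sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce sharp bounds for the $k$-plane maximal operator, $2\le k<n$, from the Kakeya maximal estimate, which follows in every dimension from the recent proof of local smoothing. For Haar measure we prove the affine invariant endpoint bound $L^{n/k,1}\to L^n$, with no $\eps$-loss. It contains both conjectures of R.~Oberlin on $k$-plane maximal operators, endpoints included. For a Frostman measure of dimension $t=k(n-k-1)+\beta$ with $\beta>1$, we prove $L^p$ bounds for all $p>\max\{2,n/k\}$. When $2k\le n$ this range is optimal, and it replaces the range $p\ge n-k+1$ given by a theorem of Li. For integer $t$ we obtain $L^p$--$L^q$ bounds for all $q<\beta p$, which is optimal up to the endpoint.
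\end{abstract}
\maketitle

\section{Introduction}
\subsection{$(n,k,t)$-sets}
Let $G(n,k)$ be the Grassmannian, with its Haar probability measure. A subset of $\R^n$ is an $(n,k,t)$-set if the directions of the unit $k$-disks that it contains form a set of Hausdorff dimension at least $t$. It is an $(n,k)$-set if every direction occurs. Besicovitch found $(n,1)$-sets of measure zero. On the other hand, $(n,k)$-sets were shown to have positive measure by Falconer \cite{Fal} for $2k>n$, by Bourgain \cite{Bou} for $2^{k-1}+k\ge n$, and by R.~Oberlin \cite{Ob07,Ob10} for $(1+\sqrt2)^{k-1}+k>n$.

Throughout the paper
\[
2\le k<n,\qquad m=n-k,\qquad t=k(m-1)+\beta,\qquad \beta\le k .
\]
Improving on Fraser, Harris and Kroon \cite{FHK}, Li \cite{Li} proved that $(n,k,t)$-sets have positive measure if $\beta>1$ and either $2k>n$ or $(n,k)=(4,2)$. Li also gave null examples with $\beta=1$, and reduced the remaining cases to a Kakeya estimate in $\R^{m+1}$.

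\subsection{Maximal Operators}
For a Borel function $f$ and $V\in G(n,k)$, put
\[
\M^{n,k}f(V)=\sup_x\int_{x+V}|f|\,d\H^k,\qquad
\M^{n,k}_\delta f(V)=\sup_x\delta^{-m}\int_{\mathcal N_\delta(x+V)}|f| ,
\]
where $\mathcal N_\delta$ is the $\delta$-neighborhood. We often write $\M=\M^{n,k}$. The Kakeya maximal estimate in $\R^d$ states that for all $\eps>0$ and all $g$ supported in $B(0,1)$,
\begin{equation}\tag{$K_d$}
\|\M^{d,1}_\delta g\|_{L^d(G(d,1))}\lesssim_\eps\delta^{-\eps}\|g\|_{L^d(\R^d)} .
\end{equation}
C\'ordoba \cite{Cor} proved $(K_2)$. After the work of Wang and Zahl \cite{WZ}, $(K_3)$ was proved in a manuscript of OpenAI \cite{OAIa}. A further manuscript \cite{OAIb}, presented in \cite{Wang}, proves the local smoothing conjecture in all dimensions. This gives $(K_d)$ for every $d$, by way of the Bochner--Riesz and restriction conjectures \cite{Sog,Tao,Wol}. These manuscripts are recent, and we use them only through $(K_d)$. We therefore display $(K_d)$ as a hypothesis wherever it is needed.

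Together with \cite[Theorem 1.4]{Li}, $(K_{m+1})$ settles the question of positive measure. It gives $L^p\to L^p(\mu)$ bounds for $p\ge m+1$, for Frostman measures $\mu$ with $\beta>1$. As Li points out, that argument does not reach the natural exponent $n/k$.

For Haar measure, Oberlin \cite{Ob07} conjectured that, for $f$ supported in $B(0,1)$,
\begin{align}
\|\M^{n,k}f\|_q&\lesssim\|f\|_p,&& p>n/k,\quad 1\le q\le kp,\label{c1}\\
\|\M^{n,k}_\delta f\|_q&\lesssim\delta^{k-n/p}\|f\|_p,&& 1\le p<n/k,\quad 1\le q\le mp'.\label{c2}
\end{align}
The case $m=1$ goes back to D.~Oberlin and Stein \cite{OS}. The mixed norm estimates of Drury \cite{Dru} and Christ \cite{Ch84} give \eqref{c2} for $p\le(n+1)/(k+1)$, and Fourier methods give more when $p\le2$. For $2k>n$, \eqref{c1} with $q=2$ is \cite[Theorem 1.3]{Li}. Iterating X-ray estimates, as in \cite{Ob07,Ob10}, does not give the full range of $q$. The same difficulty arises over finite fields, where the Kakeya estimate has long been known; see \cite[Conjecture 4.13]{EOT}.

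\subsection{Frostman measures}
A finite measure $\mu$ is a $t$-dimensional Frostman measure if $\mu(B(V,r))\lesssim r^t$ for all $V$ and $r$.

\begin{thm}\label{frostman}
Assume $(K_d)$ for $2\le d\le n$. Let $\mu$ be a $t$-dimensional Frostman measure on $G(n,k)$ with $\beta>1$. Then
\[
\|\M^{n,k}f\|_{L^q(\mu)}\lesssim\|f\|_{L^p(\R^n)},\qquad \operatorname{supp}f\subset B(0,1),
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $p>\max\{2,n/k\}$ and $q\le p$;
\item[(ii)] $p>\max\{2,n/k\}$ and $q<\lfloor\beta\rfloor p$;
\item[(iii)] $p\ge m+1$ and $q<\beta p$.
\end{enumerate}
\end{thm}

The conditions $\beta>1$, $p>n/k$ and $q\le\beta p$ are all necessary; see Section \ref{sharp}. Hence for $2k\le n$ the range in (i) is optimal for every $t$. If moreover $t$ is an integer, (ii) gives all admissible pairs $(p,q)$ off the line $q=\beta p$.

Three cases are not settled here: that line, when $\beta<k$; the region $\lfloor\beta\rfloor p\le q<\beta p$, $p<m+1$, when $t$ is not an integer; and $p\le2$ when $2k>n$.

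\subsection{Haar measure}
For Haar measure we obtain the endpoint inequality.

\begin{thm}\label{haar}
Assume $(K_{m+1})$. Then every Borel set $E\subset\R^n$ satisfies
\[
\int_{G(n,k)}\Big(\sup_x\H^k\big(E\cap(x+V)\big)\Big)^n\,dV\le C_{n,k}\,|E|^k .
\]
Equivalently, $\M^{n,k}$ maps $L^{n/k,1}(\R^n)$ to $L^n(G(n,k))$.
\end{thm}

The hypothesis has an $\eps$-loss and the conclusion has none. For $k=1$ the inequality is false, by Besicovitch's example.

\begin{cor}\label{conj}
Assume $(K_{m+1})$. Then \eqref{c1} and \eqref{c2} hold in their entire ranges.
\end{cor}

\subsection{Positive measure}
Our method also lowers the dimension in which a Kakeya estimate is needed. The conclusion below follows from \cite{Li} and \cite{OAIb}, but our proof uses neither \cite{OAIa} nor \cite{OAIb}.

\begin{thm}\label{positive}
Suppose $n\le3k-2$ or $n-k<k^{-2}(1+\sqrt2)^{k-5}$. Then $(n,k,t)$-sets have positive measure whenever $t>k(n-k-1)+1$.
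\end{thm}

\subsection*{Organization}
Section \ref{high} shows that high frequencies are harmless, by a block version of the lifting argument of \cite{Bou,Ob07,Li}. In Section \ref{fr} we represent planes by $m\times k$ matrices and prove one entropy inequality for each monotone path through the matrix. Adding the inequalities for nested paths gives Theorem \ref{frostman}. In Section \ref{ha} we show that near-equality in the resulting Haar measure bound forces $E$ to concentrate in an ellipsoid, and we use this to remove the $\eps$. Section \ref{sets} proves Theorem \ref{positive}.

\section{Maximal Operators, high frequencies}\label{high}
\subsection{Local coordinates}
Write $x=(y,z)\in\R^k\times\R^m$. For $A\in\R^{m\times k}$ and $b\in\R^m$ we identify $P=(A,b)$ with the plane $z=Ay+b$. Put
\begin{gather*}
Tf(A,b)=\int f(y,Ay+b)\,dy,\qquad Nf(A)=\sup_b|Tf(A,b)|,\\
N_\delta f(A)=\sup_b\,(2\delta)^{-m}\int_{[-\delta,\delta]^m}T|f|(A,b+u)\,du .
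\end{gather*}
Unless we say otherwise, functions are supported in a fixed ball and matrices lie in a fixed bounded set. Finitely many rotated charts of this kind cover $G(n,k)$. In each of them $N|f|\sim\M f$ and $N_\delta f\sim\M^{n,k}_\delta f$, and Haar measure is comparable to Lebesgue measure, which has $\beta=k$. To bound $\M$ on $L^p$ it suffices to treat continuous $f\ge0$, by taking lower semicontinuous majorants and using monotone convergence.

Let $\mu_\delta$ be the convolution of $\mu$ with the uniform probability measure on $B(0,\delta)$. It is again Frostman, and its density is $O(\delta^{\beta-k})$. Since $N_\delta f(A)\sim N_\delta f(\tilde A)$ for $|A-\tilde A|\le\delta$, we have
\begin{equation}\label{blur}
\|N_\delta f\|_{L^q(\mu)}\sim\|N_\delta f\|_{L^q(\mu_\delta)} .
\end{equation}

Fix $\phi\in C_c^\infty(\R^m)$ with integral $1$ and vanishing moments of orders $1,\dots,n$. For dyadic $\delta\le1$, let $f^\delta$ be the convolution of $f$ with $\delta^{-m}\phi(\cdot/\delta)$ in the variable $z$. Put $f_1=f^1$, and $f_\delta=f^\delta-f^{2\delta}$ for $\delta<1$. Then $Nf^\delta+Nf_\delta\lesssim N_\delta f$. For continuous $f$ we also have $Nf\le\sum_\delta Nf_\delta$.

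\subsection{Two $L^2$ estimates}
Let $1\le j\le k$. Split $y=(y',y'')$ and $A=(A',A'')$ after the first $j$ coordinates and columns. Put
\[
Xf(A';y'',z)=\int f(y',y'',z+A'y')\,dy' .
\]
Let $X^*_\delta f$ be the supremum of $|Xf_\delta|$ over all perturbations of $(A',z)$ of size at most $C\delta$, where $C$ is a large constant. The next lemma is standard, and is also valid for $k=1$.

\begin{lem}\label{smooth}
For $2\le p\le\infty$ we have $\|X^*_\delta f\|_p\lesssim\delta^{j/p}\|f\|_p$.
\end{lem}
\begin{proof}
The cases $p=\infty$ and $\delta=1$ are trivial, so by interpolation let $p=2$ and $\delta<1$. The Fourier transform of $Xf_\delta$ in $z$ is $\hat f(-A'^T\zeta,y'',\zeta)\hat\psi(\delta\zeta)$. Here $\hat f$ is the transform in $(y',z)$, and $\hat\psi(\zeta)=\hat\phi(\zeta)-\hat\phi(2\zeta)$. The image of Lebesgue measure under $A'\mapsto A'^T\zeta$ has density $O(|\zeta|^{-j})$, and $|\zeta|^{-j}|\hat\psi(\delta\zeta)|^2\lesssim\delta^j$. Hence $\|Xf_\delta\|_2\lesssim\delta^{j/2}\|f\|_2$.

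Applying $\delta\partial$, in an entry of $A'$ or of $z$, only multiplies $f$ by a bounded function and replaces $\psi$ by a derivative. So the same bound holds for all such derivatives. Now apply the Sobolev inequality on cubes of side $\sim\delta$ in $(A',z)$.
\end{proof}

We next introduce random coordinates $\omega$. Choose $u_1,\dots,u_m\in\R^m$ and $v_1,\dots,v_k\in\R^k$ independently and uniformly in small balls around the standard basis vectors. Then reorder the $v_i$ by a uniformly random permutation. Define
\[
y_i^\omega=v_i\cdot y,\qquad z=\sum_\alpha z^\omega_\alpha u_\alpha,\qquad A=\sum_{\alpha,i}A^\omega_{\alpha i}\,u_\alpha v_i^T .
\]
These changes of variables are uniformly bi-Lipschitz and preserve the form $z=Ay+b$.

For a set $R$ of cells $(\alpha,i)$, let $A_R$ be the corresponding entries of $A$, and let $\pi_\omega A=A^\omega_R$. A \emph{matching} is a set of cells in distinct rows and distinct columns. The following is a variant of the Fourier proof of Marstrand's projection theorem.

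\begin{lem}\label{proj}
Suppose the complement of $R$ contains a matching of size $c$. Then
\[
\E_\omega\|(\pi_\omega)_*(g\mu_\delta)\|_2^2\lesssim_\eps\delta^{-(k-\beta-c)_+-\eps}\|g\|^2_{L^2(\mu_\delta)} .
\]
\end{lem}
\begin{proof}
For $c=0$ use the bound on the density of $\mu_\delta$. Let $c\ge1$. The frequency variable dual to $A^\omega_{\alpha i}$ is $u_\alpha^T\Xi v_i$. The pushforward is obtained by integrating $g\mu_\delta$ against a smooth cutoff in the variables outside $R$. By Plancherel and Cauchy--Schwarz,
\[
\|(\pi_\omega)_*(g\mu_\delta)\|_2^2\lesssim\int|\widehat{g\mu_\delta}(\Xi)|^2\prod(1+|u_\alpha^T\Xi v_i|)^{-2}\,d\Xi ,
\]
where the product runs over the matching.

Given the permutation, the factors are independent. Averaging in $u_\alpha$ and then in $v_i$ shows that each has mean $\lesssim\log(2+|\Xi|)/(1+|\Xi|)$. Put $c'=c-\eps/2$, where we may assume $\eps<1$. The expectation is then at most a constant times
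\[
\int|\widehat{g\mu_\delta}(\Xi)|^2|\Xi|^{-c'}d\Xi\lesssim\iint|g(A)||g(\tilde A)|\,|A-\tilde A|^{c'-km}\,d\mu_\delta(A)\,d\mu_\delta(\tilde A) .
\]
A dyadic decomposition gives
\[
\sup_A\int|A-\tilde A|^{c'-km}d\mu_\delta(\tilde A)\lesssim\delta^{-(k-\beta-c')_+}\log(2/\delta),
\]
and Schur's test completes the proof.
\end{proof}

\subsection{Lifting in blocks}
Fix $2\le p<\infty$ and $\eps>0$. Call a pair of positive integers $(r,r')$ \emph{good} if
\[
\|\M_\delta^{r+r',r'}g\|_p^p\lesssim\delta^{-\eps}\|g\|_p^p,\qquad \operatorname{supp}g\subset B(0,1).
\]
By interpolation with $L^\infty$, a good pair stays good when $p$ increases.

\begin{prop}\label{block}
Let $1\le j<k$. Split the rows into consecutive blocks $I_1,\dots,I_S$, and the columns $j+1,\dots,k$ into consecutive blocks $J_1,\dots,J_S$. Suppose that every pair $(|I_s|,|J_s|)$ is good, and that $\bigcup_{s<s'}I_s\times J_{s'}$ contains a matching of size $c$. Then
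\[
\|Nf_\delta\|_{L^p(\mu)}^p\lesssim\delta^{\,j-(k-\beta-c)_+-(S+1)\eps}\|f\|_p^p .
\]
\end{prop}
\begin{proof}
Fix $\omega$ and work in its coordinates. Let $g_0=X^*_\delta f(A';\cdot)$. We remove one block at a time. At step $s$ write $I=I_s$ and $J=J_s$, and let the subscript $+$ refer to all later blocks. Define
\[
g_s(y_+,z_+)=\sup_{b}\,(2\delta)^{-|I|}\iint g_{s-1}\big(y_J,\,y_+,\,b+u+A_{I\times J}\,y_J,\,z_++A_{+\times J}\,y_J\big)\,du\,dy_J ,
\]
where $u$ ranges over $[-\delta,\delta]^{I}$. Apply goodness for fixed $y_+$, $z_+$ and $A_{+\times J}$, and integrate in $y_+,z_+$. This gives $\int\|g_s\|_p^p\,dA_{I\times J}\lesssim\delta^{-\eps}\|g_{s-1}\|_p^p$.

Let $R$ be the complement of $\bigcup_{s<s'}I_s\times J_{s'}$. The number $g_S$ depends only on $A^\omega_R$; call it $G_\omega(\pi_\omega A)$. By Lemma \ref{smooth}, $\|G_\omega\|_p^p\lesssim\delta^{j-S\eps}\|f\|_p^p$.

We have $N_\delta g_0(A'')\le g_S$, because at step $s$ the term $A_{I\times+}\,y_+$ is absorbed by the supremum in $b$. The definition of $X^*_\delta$ therefore gives $Nf_\delta(\tilde A)\lesssim G_\omega(\pi_\omega A)$ whenever $|A-\tilde A|\le\delta$. Consequently
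\[
\|Nf_\delta\|_{L^p(\mu)}^p\lesssim\big\|\E_\omega\,G_\omega^{p/2}\circ\pi_\omega\big\|^2_{L^2(\mu_\delta)} .
\]
To estimate the right side, test against $g\in L^2(\mu_\delta)$ and apply Cauchy--Schwarz and Lemma \ref{proj}.
\end{proof}

Taking $j=k-1$, $S=1$ and $c=0$, we recover the estimate of \cite[Section 3]{Li}: under $(K_{m+1})$,
\begin{equation}\label{decay}
\|Nf_\delta\|_{L^p(\mu)}\lesssim_\eps\delta^{(\beta-1)/p-\eps}\|f\|_p,\qquad p\ge m+1 .
\end{equation}

\section{Maximal Operators, Frostman measures}\label{fr}
\subsection{Entropy}
We write $h$ for differential entropy and $I$ for mutual information. We use the chain rule, the fact that conditioning reduces entropy, and Gibbs' inequality
\begin{equation}\label{gibbs}
h(Z)+\E\log F(Z)\le\log\int F,\qquad F\ge0 .
\end{equation}
In particular $h(Z)\le C$ for bounded $Z$. The passage between norm inequalities and entropy inequalities below is a standard duality; see \cite{CC}.

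\begin{lem}\label{line}
Assume $(K_{r+1})$. Let $(a,b,y)\in\R^r\times\R^r\times\R$ be a bounded random vector with finite entropy. For $0<\eps<1$,
\[
h(a)+(r+1)\,h(y\,|\,a,b)\le h(y,ay+b)-\eps\,h(b\,|\,a)+C_\eps .
\]
\end{lem}
\begin{proof}
Let $p=r+1$, and consider $T$ for lines in $\R^{r+1}$. By $(K_{r+1})$, $\|Tg_\delta\|_{L^p_aL^\infty_b}\lesssim\delta^{-\eps'}\|g\|_p$ for every $\eps'>0$. By Lemma \ref{smooth}, $\|Tg_\delta\|_{L^p_aL^p_b}\lesssim\delta^{1/p}\|g\|_p$. H\"older's inequality and summation in $\delta$ give
\[
\|Tg\|_{L^p_aL^{p/\eps}_b}\lesssim_\eps\|g\|_p .
\]
Let $g^p$ be the density of $(y,ay+b)$. Applying \eqref{gibbs} in $a$, then in $b$, then in $y$, we get
\[
\log\|Tg\|_{L^p_aL^{p/\eps}_b}\ge\tfrac1ph(a)+\tfrac\eps ph(b\,|\,a)+h(y\,|\,a,b)-\tfrac1ph(y,ay+b).\qedhere
\]
\end{proof}

A \emph{configuration} is a bounded random triple $(A,b,y)$ with bounded density. It describes a random point $x=(y,Ay+b)$ on a random plane $P=(A,b)$. Put
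\[
\ell_i=-h(y_i\,|\,y_{i+1},\dots,y_k,P),\qquad \ell=\sum_i\ell_i=-h(y\,|\,P),\qquad \Lambda=|h(b\,|\,A,y)| .
\]
A \emph{path} is a nondecreasing map $\gamma:\{1,\dots,m\}\to\{1,\dots,k\}$. We associate with it the sets of cells $\Gamma=\{(\alpha,\gamma(\alpha))\}$ and $U=\{(\alpha,i):i<\gamma(\alpha)\}$.

\begin{lem}\label{path}
Let $r_i=|\gamma^{-1}(i)|$, and assume $(K_{r_i+1})$ whenever $r_i>0$. Then every configuration satisfies
\[
h(A_\Gamma\,|\,A_U)\le h(x\,|\,A_U)+\ell+\sum_ir_i\ell_i+\eps\Lambda+C_\eps .
\]
\end{lem}
\begin{proof}
Let $I_i=\gamma^{-1}(i)$ and $z^i=b+\sum_{i'\ge i}A_{\cdot\,i'}\,y_{i'}$. Define
\[
x^i=\big(y_i,\dots,y_k,(z^i_\alpha)_{\gamma(\alpha)\ge i}\big),\qquad a^i=A_{I_i\times\{i\}},\qquad W_i=(A_U,a^1,\dots,a^{i-1}).
\]
Thus $x^1=x$, and $x^{k+1}$ is empty. If $\gamma(\alpha)>i$, then $z^i_\alpha=z^{i+1}_\alpha+A_{\alpha i}y_i$ and $A_{\alpha i}$ is an entry of $A_U$. So, given $W_i$, a volume preserving shear takes $x^i$ to $(x^{i+1},y_i,z^i_{I_i})$. Hence
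\[
h(x^i\,|\,W_i)=h(x^{i+1}\,|\,W_i)+h(y_i,z^i_{I_i}\,|\,x^{i+1},W_i).
\]

The point $(y_i,z^i_{I_i})$ lies on the line with slope $a^i$ and intercept $b^i=z^{i+1}_{I_i}$. Apply Lemma \ref{line} conditionally on $(x^{i+1},W_i)$; if $r_i=0$ its conclusion is trivial. Two observations control the terms that appear.

First, $a^i,b^i,x^{i+1},W_i$ are functions of $(P,y_{i+1},\dots,y_k)$. So the entropy of $y_i$ given them is at least $-\ell_i$.

Second, $a^i,x^{i+1},W_i$ are functions of $A$, $y$ and $(b_\alpha)_{\gamma(\alpha)>i}$. So the entropy of $b^i$ given them is at least $h(b\,|\,A,y)-C\ge-\Lambda-C$.

Therefore
\begin{align*}
h(x^i\,|\,W_i)&\ge h(x^{i+1}\,|\,W_i)+h(a^i\,|\,x^{i+1},W_i)-(r_i+1)\ell_i-\eps\Lambda-C_\eps\\
&=h(a^i\,|\,W_i)+h(x^{i+1}\,|\,W_{i+1})-(r_i+1)\ell_i-\eps\Lambda-C_\eps .
\end{align*}
Sum over $i$ and rename $\eps$.
\end{proof}

Configurations arise as follows. Let $E$ be a bounded Borel set, and let $A$ be a random matrix with bounded density such that $N_\delta1_E(A)>\lambda$. Since $T1_E\lesssim1$, the set $\{b:T1_E(A,b)>\lambda/2\}$ has measure $\gtrsim\lambda\delta^m$. Choose $b$ uniformly in this set, and then $y$ uniformly in $\{y:(y,Ay+b)\in E\}$. We obtain a configuration with $x\in E$ and
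\begin{equation}\label{config}
h(x)\le\log|E|,\qquad \ell\le\log(2/\lambda),\qquad \Lambda\lesssim\log\frac C{\lambda\delta}.
\end{equation}

\subsection{Estimates for $N_\delta$}
\begin{prop}\label{nested}
Assume $(K_d)$ for $2\le d\le m+1$. Let $\nu$ be an integer with $1\le\nu\le\beta$, and suppose that $m\ge k$ or $\nu=k$. Then for $p>n/k$ and $\eps>0$,
\[
\|N_\delta f\|_{L^{\nu p}(\mu)}\lesssim_\eps\delta^{-\eps}\|f\|_p .
\]
\end{prop}
\begin{proof}
Let $\Omega=\{N_\delta1_E>\lambda\}$, so that $\lambda\lesssim1$ if $\Omega$ is nonempty. By \eqref{blur} and the Marcinkiewicz theorem, it suffices to prove that for every $\eps>0$,
\begin{equation}\label{rwt}
\lambda^{\nu n/k}\mu_\delta(\Omega)\lesssim_\eps(\lambda\delta)^{-\eps}|E|^\nu .
\end{equation}
Let $A$ have law $1_\Omega\mu_\delta/\mu_\delta(\Omega)$, and form a configuration satisfying \eqref{config}. Passing to the coordinates $\omega$ changes $h(x)$, $\ell$ and $\Lambda$ by $O(1)$.

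Put $c=k-\nu$, and consider the paths
\[
\gamma_s(\alpha)=s+\min\{\alpha-1,c\},\qquad s=1,\dots,\nu .
\]
They are nested, in the sense that $U_{s+1}=U_s\cup\Gamma_s$. Let $R=U_\nu\cup\Gamma_\nu$, and let $n_i$ be the number of pairs $(s,\alpha)$ with $\gamma_s(\alpha)=i$. Add the inequalities of Lemma \ref{path} for these paths, in the coordinates $\omega$. Their left sides sum to $h(A^\omega_R)-h(A^\omega_{U_1})\ge h(A^\omega_R)-C$. So
\begin{equation}\label{sum}
h(\pi_\omega A)\le\nu\log|E|+\nu\ell+\sum_in_i\ell_i^\omega+\eps\log\frac1{\lambda\delta}+C_\eps .
\end{equation}
We now average over $\omega$.

The cells $(\alpha,\alpha+\nu)$, $1\le\alpha\le c$, form a matching outside $R$, and $c\ge k-\beta$. A random vector with density $\rho$ has entropy at least $-\log\|\rho\|_2^2$. By Jensen's inequality and Lemma \ref{proj} with $g=1_\Omega/\mu_\delta(\Omega)$,
\[
\E_\omega h(\pi_\omega A)\ge\log\mu_\delta(\Omega)-\eps\log(1/\delta)-C_\eps .
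\]

Let $\bar\ell_i=\E_\omega\ell_i^\omega$. The $v_i$ are exchangeable and conditioning reduces entropy. Hence $\bar\ell_1\ge\dots\ge\bar\ell_k$, as in the proof of Han's inequality. We claim that
\begin{equation}\label{count}
n_1+\dots+n_i\le\nu mi/k,\qquad 1\le i\le k,
\end{equation}
with equality for $i=k$. For $\nu=k$ this is clear, so suppose $m\ge k$. If $i\le c$, each path has at most $i\le mi/k$ cells in the first $i$ columns. Now let $i=c+j$ with $1\le j\le\nu$. Then $j$ of the paths have $m$ cells in the first $i$ columns, and the others have at most $c\le cm/k$. The total is at most $jm+(\nu-j)cm/k=\nu mi/k$, which proves the claim.

By \eqref{count} and summation by parts, $\sum_in_i\bar\ell_i\le\frac{\nu m}k\ell+C$. Since $\nu+\nu m/k=\nu n/k$, the average of \eqref{sum}, together with \eqref{config}, gives \eqref{rwt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{frostman}]
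It suffices to bound $\|Nf_\delta\|_{L^q(\mu)}$ by $\delta^\eta\|f\|_p$ for some $\eta>0$. We may assume $q\ge p$. We interpolate after linearizing the supremum.

For (i) and (ii), suppose first that $m\ge k$. Proposition \ref{nested} gives $\|Nf_\delta\|_{L^{q_0}(\mu)}\lesssim\delta^{-\eps}\|f\|_{p_0}$ whenever $p_0>n/k$ and $q_0\le\lfloor\beta\rfloor p_0$. The point $(1/p,1/q)$ is a convex combination of such a point $(1/p_0,1/q_0)$ and of $(\frac1{m+1},\frac1{m+1})$, with positive weight on the latter. Interpolation with \eqref{decay} gives the required decay.

If $m<k$, add $k-m$ coordinates to $z$. Multiply $f$ by a cutoff in these coordinates, and give the new rows of $A$ Lebesgue measure on a cube. This \emph{padding} preserves $\beta$, and reduces (i) and (ii) to the case $m=k$, where $n/k=2$.

For (iii), apply Proposition \ref{nested} to Lebesgue measure with $\nu=k$. By \eqref{blur} and the bound on the density of $\mu_\delta$,
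\[
\|Nf_\delta\|_{L^{kp}(\mu)}\lesssim\delta^{(\beta-k)/(kp)-\eps}\|f\|_p .
\]
Interpolating with \eqref{decay} gives the bound $\delta^{\beta/q-1/p-\eps}$ for $p\le q\le kp$. For small $\eps$ the exponent is positive when $q<\beta p$.
\end{proof}

\subsection{Sharpness of Theorem \ref{frostman}}\label{sharp}
The function $|x|^{-k}(\log(e/|x|))^{-1}1_{B(0,1)}$ belongs to $L^{n/k}$ and is not integrable on any $k$-plane through the origin. So $p>n/k$ is necessary for every $\mu\ne0$.

Next, give the first $m-1$ rows of $A$ Lebesgue measure on a cube. Give the last row an Ahlfors regular measure of dimension $\beta$ whose support contains $0$. If $f$ is the indicator of $B(0,1)\cap\{|z_m|\le\delta\}$, then $Nf\gtrsim1$ on a set of measure $\gtrsim\delta^\beta$. So $q\le\beta p$ is necessary.

Finally, the null sets of \cite[Section 4.2]{Li} rule out every estimate with $p<\infty$ when $\beta=1$.

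\section{Maximal Operators, Haar measure}\label{ha}
In this section we assume $(K_{m+1})$. For $0<|E|<\infty$, define the affine invariant quantity
\[
\theta(E)=\sup\Big\{\frac{|E\cap Q|}{|E|}:\ Q\text{ an ellipsoid},\ |Q|=|E|\Big\}.
\]

\subsection{Near-extremizers for the $k$-plane transform}
The first lemma is essentially due to Gressman \cite{Gre}.

\begin{lem}\label{det}
Let $\sigma$ be an absolutely continuous probability measure on $\R^d$. Let $v$ be the infimum of the volumes of rectangular boxes $B$ with $\sigma(B)\ge1/2$. Then independent samples $\xi_1,\dots,\xi_d$ from $\sigma$ satisfy $|\det(\xi_1,\dots,\xi_d)|\ge2^{-d}v$ with probability at least $(2d)^{-d}$.
\end{lem}
\begin{proof}
Given $W_j=\operatorname{span}(\xi_1,\dots,\xi_{j-1})$, choose $r_j$ with $\sigma\{\operatorname{dist}(\cdot,W_j)>r_j\}=1/(2d)$. With probability $(2d)^{-d}$ we have $\operatorname{dist}(\xi_j,W_j)>r_j$ for all $j$, and then $|\det|\ge\prod r_j$. The set where $\operatorname{dist}(\cdot,W_j)\le r_j$ for all $j$ has measure at least $1/2$. It lies in a box with sides $2r_j$ along the Gram--Schmidt basis of the $\xi_j$. So $v\le2^d\prod r_j$.
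\end{proof}

\begin{lem}\label{inverse}
Suppose $0<\kappa\le1/2$ and $\iint(T1_E)^{n+1}dA\,db\ge\kappa|E|^{k+1}$. Then $\theta(E)\gtrsim\kappa^C$, where $C=C(n)$.
\end{lem}
\begin{proof}
For a plane $P=(A,b)$, let $Y=\{y:(y,Ay+b)\in E\}$. Put $x_j=(y_j,Ay_j+b)$ and $\Delta=\det(y_1-y_0,\dots,y_k-y_0)$; in this proof $y_0,\dots,y_k$ denote points of $\R^k$. A linear change of variables in $(A,b)$ gives Drury's identity \cite{Dru}:
\begin{equation}\label{drury}
\iint\!\int_{Y^{k+1}}F(x_0,\dots,x_k)\,|\Delta|^m\,dy_0\cdots dy_k\,dA\,db=\int_{E^{k+1}}F .
\end{equation}
Call $P$ \emph{compact} if $\int_{Y^{k+1}}|\Delta|^m\le2\kappa^{-1}|Y|^{n+1}$. By \eqref{drury} with $F=1$, the compact planes contribute at least $\frac\kappa2|E|^{k+1}$ to $\iint(T1_E)^{n+1}$.

Let
\[
\Phi=\int_{-1}^1(1-|s|)\,1_E\big(x_2+s(x_1-x_0)\big)\,ds\le1 .
\]
We claim that every compact plane satisfies
\begin{equation}\label{claim}
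\int_{Y^{k+1}}\Phi\,|\Delta|^m\gtrsim\kappa^C|Y|^{n+1}.
\end{equation}
For some $y_0$, the mean of $|\Delta|^m$ over $y_1,\dots,y_k\in Y$ is at most $2\kappa^{-1}|Y|^m$. By Lemma \ref{det}, half of $Y$ lies in a box of volume $\lesssim\kappa^{-1}|Y|$. The two sides of \eqref{claim} scale alike under affine maps in $y$, so we may assume that this box is $[0,1]^k$. Then $|Y|\le2$, and $Y'=Y\cap[0,1]^k$ has measure $\gtrsim\kappa$. For $u\in[-1,1]^k$, Cauchy--Schwarz gives
\[
\int_{-1}^1(1-|s|)\,|Y'\cap(Y'-su)|\,ds=\Big\|\int_0^11_{Y'}(\cdot+su)\,ds\Big\|_2^2\gtrsim|Y'|^2 .
\]
Thus $\int_{(Y')^{k+1}}\Phi\gtrsim\kappa^{k+2}$. The tuples in the cube with $|\Delta|<s$ have measure $O(s^{1/k})$. Discarding them, with $s$ a small multiple of $\kappa^{k(k+2)}$, proves \eqref{claim}.

By \eqref{drury} and \eqref{claim}, the mean of $\Phi$ over $E^{k+1}$ is at least $\kappa_1$, where $\kappa^C\lesssim\kappa_1\le1$. Let $\sigma$ be the probability measure with density $|\widehat{1_E}|^2/|E|$, and note that this density is at most $|E|$. By Plancherel, the mean of $\Phi$ over $x_2\in E$ equals
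\[
\int\Big(\frac{\sin\pi\xi\cdot(x_1-x_0)}{\pi\xi\cdot(x_1-x_0)}\Big)^2d\sigma(\xi).
\]
So we can fix $x_0$ such that, for a proportion $\gtrsim\kappa_1$ of the points $x_1\in E$, the slab $\{\xi:|\xi\cdot(x_1-x_0)|\le1/\kappa_1\}$ has $\sigma$-measure $\gtrsim\kappa_1$.

For such an $x_1$, apply Lemma \ref{det} to the normalized restriction of $\sigma$ to the slab. Its density is $O(|E|/\kappa_1)$, so $v\gtrsim\kappa_1/|E|$. Hence, with $\sigma^{\otimes n}$-probability $\gtrsim\kappa_1^n$, all of $\xi_1,\dots,\xi_n$ lie in the slab and $|\det(\xi_1,\dots,\xi_n)|\gtrsim\kappa_1/|E|$.

By Fubini's theorem, a single tuple $(\xi_1,\dots,\xi_n)$ has this property for a proportion $\gtrsim\kappa_1^{n+1}$ of the points $x_1\in E$. These points lie in a parallelepiped of volume $\lesssim\kappa_1^{-n-1}|E|$. It can be covered by $O(\kappa_1^{-n-1})$ ellipsoids of volume $|E|$. So $\theta(E)\gtrsim\kappa_1^{2n+2}$.
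\end{proof}

\subsection{An estimate with a gain}
\begin{prop}\label{gain}
There is $\eta=\eta(n)\in(0,1/2]$ such that, for all $\eps>0$ and all Borel sets $E\subset B(0,1)$ of positive measure,
\[
\|\M1_E\|_n^n\lesssim_\eps|E|^{k-\eps}\,\theta(E)^\eta .
\]
\end{prop}
\begin{proof}
By outer regularity we may assume that $E$ is open. Since $\theta(E)\gtrsim|E|$, we may assume $|E|\le1/2$. Let $\Omega_0=\{N1_E>2\lambda\}$. It suffices to prove
\begin{equation}\label{goal}
\lambda^n|\Omega_0|\lesssim_\eps|E|^{k-\eps}\theta(E)^\eta ,
\end{equation}
since integration over $|E|^{(k+1)/n}\le\lambda\lesssim1$ costs only a logarithm, and smaller $\lambda$ contribute $O(|E|^{k+1})$. We may also assume $\lambda^n|\Omega_0|\ge|E|^{k+1}$.

Choose a continuous $f$ with $0\le f\le1_E$ and $|\{Nf>2\lambda\}|\ge|\Omega_0|/2$. We have $Nf\le Nf^\delta+\sum_{\delta'<\delta}Nf_{\delta'}$. By \eqref{decay} with $\beta=k$, the sum has $L^{m+1}$ norm bounded by a positive power of $\delta$. So for a suitable $\delta\sim|E|^C$ we have $N_\delta1_E\gtrsim\lambda$ on a set $\Omega$ with $|\Omega|\ge|\Omega_0|/4$. Take $A$ uniform in $\Omega$ and form a configuration as in \eqref{config}. Both $\ell$ and $\Lambda$ are $\lesssim\log(1/|E|)$.

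\emph{Step 1: the deficit.} Let $a_1,\dots,a_k$ be the columns of $A$. Put $w_i=-h(a_i\,|\,a_1,\dots,a_{i-1})$, so that $w=\sum w_i=-\log|\Omega|$. Let $\mathcal E=\eps\log(1/|E|)+C_\eps$, with $C_\eps$ large. Lemma \ref{path} for the constant path $\gamma\equiv i$ gives
\[
d_i:=w_i+m\ell_i+\ell+h(x)+\mathcal E\ \ge\ I(x;a_1,\dots,a_{i-1})\ \ge0 .
\]
Define
\[
L=w+n\ell+k\log|E|+(k+1)\mathcal E=\sum_id_i+k\big(\log|E|-h(x)\big)+\mathcal E .
\]
Each term on the right is nonnegative, and hence at most $L$. Write $a=a_1$. Using $d_1$, and also $d_2$ (here we need $k\ge2$), we find
\begin{equation}\label{tight}
w_1+m\ell_1+\ell=-\log|E|+O(L),\qquad I(x;a)\le L .
\end{equation}
In this proof the constants in $O(L)$ do not depend on $\eps$. By \eqref{config},
\[
\lambda^n|\Omega|\lesssim_\eps|E|^{k-(k+1)\eps}e^{-L}.
\]
So \eqref{goal} follows once we prove $\theta(E)\ge e^{-O(L)}$.

\emph{Step 2: a displacement that is almost independent of $x$.} Let $y_*=(y_2,\dots,y_k)$. Given $(P,y_*)$, let $\tilde y_1$ be an independent copy of $y_1$, and put $\tau=\tilde y_1-y_1$. The point $\tilde x=x+\tau(e_1,a)=(\tilde y_1,y_*,\tilde z)$ has the same law as $x$. We have $h(\tau)\ge h(\tau\,|\,x,a)\ge-\ell_1$. By \eqref{tight},
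\begin{equation}\label{ta}
h(\tau,a\,|\,x)\ge-w_1-\ell_1-L .
\end{equation}
The map $(\tau,a)\mapsto(\tau,\tau a)$ has Jacobian $|\tau|^m$. Therefore
\[
h(\tau,a\,|\,x)+m\,\E\log|\tau|=h(\tilde y_1,\tilde z\,|\,x)\le h(x)-h(y_*)\le\log|E|+\ell-\ell_1 .
\]
With \eqref{ta} and \eqref{tight}, this gives $\E\log|\tau|\le-\ell_1+O(L)$.

On the other hand, \eqref{gibbs} with $F(\tau)=|\tau|^{\eps-1}$ on a bounded interval gives $h(\tau)\le(1-\eps)\E\log|\tau|+C_\eps$. Since $h(\tau)\ge-\ell_1$ and $\eps|\ell_1|=O(L)$, we conclude that
\begin{equation}\label{tau}
h(\tau)=-\ell_1+O(L),\qquad \E\log|\tau|=-\ell_1+O(L).
\end{equation}
In particular
\[
I(x;\tau,a)\le h(\tau)+h(a)-h(\tau,a\,|\,x)=O(L).
\]

\emph{Step 3: many parallel planes.} Given $(P,y)$, draw $(\tau',a')$ from the conditional law of $(\tau,a)$ given $x$. Then $I(P,y\,;\tau',a')=I(x;\tau,a)=O(L)$. The point $x'=x+\tau'(e_1,a')$ has the law of $\tilde x$, so it lies in $E$. It also lies on the plane
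\[
P'=(A,b'),\qquad b'=b+\tau'(a'-a).
\]
Its first component $y'=y+\tau'e_1$ satisfies
\[
h(y'\,|\,P')\ge h(y\,|\,P,\tau',a')\ge-\ell-O(L).
\]
Moreover $h(a'\,|\,P,\tau')\ge h(a\,|\,x,\tau)\ge-w_1-O(L)$, by \eqref{ta} and \eqref{tau}. Hence, by \eqref{tau} and \eqref{tight},
\[
h(b'\,|\,A)\ge h(b'\,|\,P,\tau')=h(a'\,|\,P,\tau')+m\,\E\log|\tau|\ge\ell+\log|E|-O(L).
\]
Two applications of \eqref{gibbs} now give
\begin{align*}
\log\iint(T1_E)^{n+1}&\ge h(P')+(n+1)h(y'\,|\,P')\\
&\ge-w-n\ell+\log|E|-O(L)=(k+1)\log|E|-O(L).
\end{align*}
Lemma \ref{inverse} yields $\theta(E)\ge e^{-O(L)}$.
\end{proof}

\subsection{Removing the $\eps$}
We decompose $E$ into pieces that lie in ellipsoids, in the spirit of \cite{Ch11}. Sets now need not be bounded.

Let $g$ be an invertible linear map, and let $J_g(V)$ be the factor by which it expands $k$-dimensional volume in $V$. The map $V\mapsto gV$ has Jacobian $|\det g|^kJ_g(V)^{-n}$ on $G(n,k)$; see \cite{FT}. Hence $\|\M1_E\|_n^n/|E|^k$ is affine invariant. For the same reason, volume preserving affine maps do not change the $L^n$ norm of
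\[
\M_{Q,Q'}(V)=\sup_x\min\big\{\H^k(Q\cap(x+V)),\ \H^k(Q'\cap(x+V))\big\}.
\]
We write $RQ$ for the dilate of an ellipsoid $Q$ about its center.

\begin{lem}\label{sep}
If $Q,Q'$ are ellipsoids of volume $1$, $R\ge1$ and $Q'\not\subset RQ$, then $\|\M_{Q,Q'}\|_n\lesssim R^{-\eta'}$, where $\eta'=\eta'(n)>0$.
\end{lem}
\begin{proof}
We may assume that $Q$ is a ball, so that $\M_{Q,Q'}\lesssim1$, and that $R$ is large. If $\operatorname{diam}Q'\le R^{1/2}$, then $\operatorname{dist}(Q,Q')\gtrsim R$. The directions of the planes that meet both sets then have measure $O(R^{-m/2})$.

Otherwise, take $g$ with $\det g=1$ that maps $Q'$ to a ball. Then $\M1_{Q'}\sim1/J_g$. The least singular value of $g$ is $O(R^{-1/2})$, so the product of the $k$ largest is $\gtrsim R^{1/n}$. Thus $J_g(V)\gtrsim R^{1/n}D(V)$, where $D(V)$ is the Jacobian of the orthogonal projection from $V$ onto a fixed $k$-plane. By the sublevel set estimate for polynomials, the set $\{D<s\}$ has measure bounded by a positive power of $s$. Take $s=R^{-1/(2n)}$.
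\end{proof}

The next lemma is the ball-growing argument of Awerbuch \cite{Awe}.

\begin{lem}\label{graph}
Let $H\ge1$ be an integer, and let a graph have at most $D$ vertices, $D\ge2$. The vertices can be split into $O(D^{1/H}\log D)$ classes, and each class into clusters, with the following properties. Each cluster lies within distance $H$ of one vertex, and no edge joins two different clusters of the same class.
\end{lem}
\begin{proof}
Let $B_r$ be the balls about any vertex. For some $r<H$ we have $|B_{r+1}|\le D^{1/H}|B_r|$. Declare $B_r$ a cluster, delete $B_{r+1}$, and repeat in the remaining graph. The clusters so obtained form one class, which contains a proportion at least $D^{-1/H}$ of the vertices. Start again with the vertices that are not yet in a cluster.
\end{proof}

\begin{proof}[Proof of Theorem \ref{haar}]
Proposition \ref{gain} and outer regularity show that $\M1_Z=0$ almost everywhere when $|Z|=0$. By scaling, let $|E|=1$.

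We remove pieces from $E$ in stages $j=1,2,\dots$. At stage $j$, as long as some ellipsoid of volume $1$ contains more than $2^{-j}$ of what is left, we remove that part as one piece. Let $E_j$ be the union of the pieces removed at stage $j$. What is never removed is null. So it suffices to bound $\|\M1_{E_j}\|_n$ by a negative power of $D=2^j$.

The set $E_j$ has at most $D$ pieces, each with its ellipsoid. Also
\begin{equation}\label{thin}
|E_j\cap Q|\le2/D\qquad\text{for every ellipsoid $Q$ with }|Q|\le1 .
\end{equation}
Let $R=D^{3/\eta'}$. Join two pieces if their ellipsoids satisfy $Q\subset RQ'$ and $Q'\subset RQ$. Apply Lemma \ref{graph} with a fixed $H>4n/\eta$.

Let $F$ be the union of the pieces in a cluster. It lies in $(2R)^HQ$ for one of the ellipsoids $Q$, and this has volume at most $D^{C}$ with $C=C(n)$. By \eqref{thin}, $\theta(F)\le2/(D|F|)$. Map $(2R)^HQ$ to the unit ball and apply Proposition \ref{gain} with $\eps=\min\{\frac12,\frac\eta{2C}\}$. Since $k-\eps-\eta\ge1$,
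\[
\|\M1_F\|_n^n\lesssim|F|^k\Big(\frac{D^C}{|F|}\Big)^{\eps}\Big(\frac1{D|F|}\Big)^\eta\le D^{-\eta/2}|F| .
\]

Now let $G$ be the union of the clusters $F$ in one class. Given a plane, consider a piece of $G$ that has the largest intersection with it. Every piece in another cluster is not joined to this one, and meets the plane in no larger measure. Therefore
\[
\M1_G\le\max_F\M1_F+\sum_{Q,Q'\text{ not joined}}\M_{Q,Q'} .
\]
The clusters are disjoint, so Lemma \ref{sep} gives
\[
\|\M1_G\|_n\lesssim\Big(\sum_FD^{-\eta/2}|F|\Big)^{1/n}+D^2R^{-\eta'}\lesssim D^{-\eta/(2n)} .
\]
Summing over the classes gives $\|\M1_{E_j}\|_n\lesssim D^{-\eta/(4n)}\log D$, as required. The bound on $L^{n/k,1}$ follows by decomposing $f$ into dyadic level sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
For $f$ supported in $B(0,1)$, $\M$ is bounded on $L^\infty$. The off-diagonal Marcinkiewicz theorem and Theorem \ref{haar} give \eqref{c1} with $q=kp$.

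Next, $\M^{n,k}_\delta f\lesssim\M f$ and $\|\M^{n,k}_\delta f\|_\infty\le\delta^{-m}\|f\|_1$. Interpolate with $1/p=\vartheta+(1-\vartheta)k/n$ and $1/q=(1-\vartheta)/n$. Then $q=mp'>p$, and the constant is $\lesssim\delta^{-m\vartheta}=\delta^{k-n/p}$. This is \eqref{c2}. Smaller values of $q$ follow from H\"older's inequality.
\end{proof}

\section{$(n,k,t)$-sets}\label{sets}
Put $\varrho=1+\sqrt2$. We use two known facts about good pairs, both recalled in \cite[Section 1]{Li}.

First, for every $\eps>0$ the pair $(2,1)$ is good once $p$ is large enough. This follows by interpolation from the estimate of Wang and Zahl \cite{WZ}: for every $\eps>0$ there is $K$ such that direction-separated $\delta$-tubes $T$ in the unit ball of $\R^3$, with subsets $Y(T)$ of density at least $\lambda$, satisfy $|\bigcup Y(T)|\gtrsim\delta^\eps\lambda^K\sum|T|$.

Second, if $r<\varrho^{r'-1}$, then $\M^{r+r',r'}$ is bounded on $L^p$ for some finite $p$, for functions supported in the unit ball \cite{Ob07,Ob10}. So $(r,r')$ is good for large $p$.

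\begin{proof}[Proof of Theorem \ref{positive}]
We show that $\M$ is bounded from $L^p$ to $L^p(\mu)$ for some finite $p$ whenever $\beta>1$. By the padding used in the proof of Theorem \ref{frostman}, we may increase the number of rows.

Apply Proposition \ref{block} with $j=1$. If $|J_1|=1$ and
\begin{equation}\label{hall}
|I_1|+\dots+|I_{s-1}|\ge|J_2|+\dots+|J_s|\qquad(2\le s\le S),
\end{equation}
then the columns of $J_2,\dots,J_S$ can be matched greedily with rows of earlier blocks. Thus $c=k-2$. The exponent in Proposition \ref{block} is then $\min\{1,\beta-1\}-(S+1)\eps$. It is positive for small $\eps$, and we can sum in $\delta$. It remains to choose the blocks.

If $n\le3k-2$, then $m\le2(k-1)$, and we take $k-1$ blocks of size $(2,1)$.

If $m<k^{-2}\varrho^{k-5}$, choose $J$ with $\varrho^{J-1}\le k<\varrho^J$. Take $J$ blocks of size $(2,1)$, then one of size $(k,J+1)$, and then one of size $(m,k-2J-2)$. The last pair is good because $\varrho^{k-2J-3}\ge k^{-2}\varrho^{k-5}>m$. The blocks have $k-1$ columns and at least $m$ rows in total, and they satisfy \eqref{hall}.

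We conclude as in \cite[Section 4.1]{Li}. Suppose that an $(n,k,t)$-set with $\beta>1$ is null, and enlarge it to a Borel null set $B$. For some $r$, the analytic set $\{\M1_{B\cap B(0,r)}>0\}$ has dimension greater than $k(m-1)+1$. By Frostman's lemma it carries a nonzero Frostman measure of some dimension greater than $k(m-1)+1$. This contradicts the maximal estimate.
\end{proof}

\end{document}
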